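\documentclass[11pt]{amsart}
\usepackage[a4paper,text={147mm,230mm},centering]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\Ctop{\mathcal{C}^{\mathrm{top}}}
\def\lk{\operatorname{lk}}
\def\sign{\operatorname{sign}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}

\begin{document}

\title{On topological concordance of satellites of Miyazaki knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every unknotted pattern of winding number $2$ modulo $4$ turns every Miyazaki knot into a knot of infinite order in the topological concordance group, although all these satellites are rationally slice. The same holds for any non-zero even winding number if one explicit combination of linking numbers is non-zero. Unknottedness can be replaced by a coprimality condition on Alexander polynomials.
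\end{abstract}
\maketitle

\section{Introduction}

A knot in $S^3$ is \emph{topologically slice} if it bounds a locally flat disk in $D^4$, and it is \emph{rationally slice} if it bounds a smooth disk in some rational homology ball. Ribbon knots have both properties. One way to look for a slice knot that is not ribbon is to start from a rationally slice knot and apply a satellite operation that removes its classical obstructions to sliceness. The standard companions for this purpose are the following knots, named in \cite{KW}.

\begin{definition}
A non-trivial knot is \emph{Miyazaki} if it is fibered and $-$amphicheiral and its Alexander polynomial is irreducible.
\end{definition}

The figure-eight knot $4_1$ is an example. Using the theorem of Casson and Gordon on fibered ribbon knots \cite{CG83}, Miyazaki proved that the cables $K_{2n,1}$ of such a knot are algebraically slice but not ribbon \cite{Miy}. Kim and Wu, extending work of Kawauchi, proved that Miyazaki knots are rationally slice, and they recorded Kawauchi's question of whether $K_{2n,1}$ is slice \cite{KW}.

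Nothing in this approach is special to cables. Write $U$ for the unknot, and call a pattern $P\subset S^1\times D^2$ \emph{unknotted} if $P(U)=U$. For every unknotted pattern and every Miyazaki knot, $P(K)$ is rationally slice. So the general problem is this.

\begin{question}
Can an unknotted pattern of non-zero winding number turn a Miyazaki knot into a slice knot?
\end{question}

For odd winding number the Fox--Milnor condition says no (Remark \ref{rem:odd}). For even winding number, the closest earlier results concern cables and smooth disks. Dai, Kang, Mallick, Park and Stoffregen showed that $K_{2,1}$ has infinite smooth concordance order if $K$ is Floer-thin with Arf invariant one \cite{DKMPS}. Kang, Park and Taniguchi showed the same for all the cables $(4_1)_{2n,1}$ \cite{KPT1,KPT2}. These proofs use Heegaard Floer or Seiberg--Witten theory, and do not apply to locally flat disks.

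Our first theorem treats all patterns of a given winding number at once, and it holds in the topological concordance group $\Ctop$.

\begin{theorem}\label{main1}
Let $K$ be a Miyazaki knot and let $P$ be a pattern of winding number $w\equiv2\pmod 4$. Suppose that $P$ is unknotted, or more generally that $\Delta_{P(U)}(t)$ is coprime to $\Delta_K(t^w)$. Then $P(K)$ has infinite order in $\Ctop$. In particular, $P(K)$ is not topologically slice.
\end{theorem}

\begin{remark}
Neither $P$ nor $P(K)$ is assumed to be fibered, so the theorem covers knots for which Miyazaki's argument does not even exclude ribbon disks. The coprimality cannot be dropped: the pattern $J\mapsto (J\#K)_{2,1}$ sends $K$ to a slice knot. The conclusion about the order fails for odd winding numbers, since the satellites constructed in \cite[Section 4]{KW} are $-$amphicheiral.
\end{remark}

Theorem \ref{main1} is a case of a criterion for all non-zero even winding numbers. Let $\eta=\{*\}\times\partial D^2$, regarded as a curve in $S^3-P(U)$.

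\begin{definition}\label{def:kappa}
Suppose that $P$ has even winding number $w\ne0$, and let $q$ be the largest power of $2$ dividing $w$. The $q$-fold cyclic branched cover $\Sigma_q(P(U))$ is a rational homology sphere. Let $\eta_0,\dots,\eta_{q-1}$ be the lifts of $\eta$, in cyclic order, and put
\[
\kappa(P)=\sum_{j=1}^{q-1}\Big(1-\cos\frac{2\pi j}{q}\Big)\lk(\eta_0,\eta_j).
\]
\end{definition}

\begin{theorem}\label{main2}
Let $K$ be a $-$amphicheiral knot, and let $\delta(t)$ be a symmetric irreducible factor of $\Delta_K(t)$ of multiplicity one. Let $P$ be a pattern of even winding number $w\neq0$ with $\kappa(P)\ne0$, and let $J$ be a knot. If $\Delta_{P(U)}(t)$ and $\Delta_J(t)$ are coprime to $\delta(t^w)$, then $nP(K)\#J$ is not topologically slice for any $n\ne0$.
\end{theorem}

Johanningsmeier, Kim and Miller proved that $\lk(\eta_0,\eta_1)\neq0$ whenever $w\equiv 2\pmod 4$ \cite{JKM}, and this is how Theorem \ref{main1} follows. The $(w,1)$-cable has $\kappa=w$, so the knots in Kawauchi's question are also a special case. For a fixed pattern, the coprimality condition excludes only finitely many polynomials. This gives a statement with no hypothesis on $P(U)$.

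\begin{corollary}\label{cor:rank}
Let $P$ be any pattern of winding number $2$ modulo $4$, and let $K_1,K_2,\dots$ be Miyazaki knots with distinct Alexander polynomials. The knots $P(K_i)\#-P(U)$ are rationally slice, and after finitely many are discarded they are linearly independent in $\Ctop$.
\end{corollary}

Such sequences exist by \cite[Section 4]{KW}. Thus each of these satellite operators carries knots of order two onto a set of infinite rank.

\begin{remark}
In the smooth category, linearly independent rationally slice knots were first found by Hom, Kang, Park and Stoffregen \cite{HKPS}. Lidman, Miller and Pinz\'on-Caicedo used the numbers $\lk(\eta_0,\eta_j)$, together with $d$-invariants, to produce some knot $K$ for which $P(K)\#P(-K)$ is not smoothly slice \cite{LMP}. The paper \cite{JKM} builds on that result. Miller obtained related topological results for certain patterns from Casson--Gordon invariants \cite{Miller}.
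\end{remark}

The proof has two ideas. First, the longitude of $K$ must survive in a two-step nilpotent quotient of the commutator subgroup of any slice disk group. This is the point where $D^4$ differs from a rational homology ball. Second, there are then unitary representations in which the longitude acts as a scalar depending on a parameter $\theta$. Their averaged $\rho$-invariants are a non-zero multiple of $\theta^2$ plus an error term that depends on the pattern. We cannot compute or usefully bound the error term. However, its derivative is algebraic in $e^{2\pi i\theta}$, and so it cannot cancel $\theta^2$.

The use of $\rho$-invariants and $p$-groups to obstruct sliceness goes back to \cite{CG86,Lev,Let,Fri}, and the use of deeper solvable quotients to \cite{COT}. Von Neumann $\rho$-invariants of Dehn twists over nilpotent quotients were studied in \cite{CHH}.

Section \ref{sec:prelim} collects the facts about $\rho$-invariants that we need. In Section \ref{sec:main} we prove the results above, assuming one proposition about $3$-manifolds. Section \ref{sec:examples} computes $\kappa$ for several families of patterns. Section \ref{sec:average} proves the proposition and does not involve knots. It ends with the case that we leave open, in which $4\mid w$ and $\kappa(P)=0$.

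\section{Preliminaries on $\rho$-invariants}\label{sec:prelim}

A \emph{framed manifold} is a compact oriented $3$-manifold $X$, possibly disconnected or closed, with an orientation preserving identification of each boundary component with $\R^2/\Z^2$. Each boundary torus thus has a flat metric and an oriented basis $(\mu,\lambda)$. A flat unitary bundle $\alpha$ on $X$ is \emph{admissible} if $H^*(\partial X;\alpha)=0$. This holds if each $\lambda$ acts as a scalar different from $1$.

Kirk and Lesch \cite[Section 2]{KL} define a real number $\rho(X,\alpha)$, which depends on the boundary metric but not on its extension. For closed $X$ it is the invariant of Atiyah, Patodi and Singer. We use the following properties, for admissible bundles.

\begin{itemize}
\item[(R1)] $\rho$ is additive under disjoint unions and direct sums. It is invariant under orientation preserving diffeomorphisms that are isometries on the boundary. Also $\rho(-X,\alpha)=-\rho(X,\alpha)$ and $\rho(X,\bar\alpha)=\rho(X,\alpha)$.
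\item[(R2)] If a closed oriented manifold $M$ is obtained by gluing the boundary tori of $X$ in pairs by isometries, then $\rho(M,\alpha)=\rho(X,\alpha)+c\dim\alpha$, where $c$ does not depend on $\alpha$.
\item[(R3)] Let $a\in H^1(X;\Z)$. If $\alpha\otimes u^a$ is admissible for all $u\in S^1$, then $\rho(X,\alpha\otimes u^a)$ is a bounded function of $u$, continuous off a finite set.
\item[(R4)] If $M$ is closed, then $\rho(M,\alpha)$ is constant along any path of characters on which $\dim H^*(M;\alpha)$ is constant.
\item[(R5)] If $(M,\alpha)$ bounds $(W,\alpha)$, where $W$ is a compact oriented topological $4$-manifold, then $\rho(M,\alpha)=\dim\alpha\cdot\sign W-\sign_\alpha W$.
\end{itemize}

Property (R1) follows from the definition; the last equality holds because the odd signature operator is real in dimension three. Property (R2) is the cut-and-paste formula of \cite[Section 2]{KL}, applied to $X$ and a union of product collars. The collars have $\rho=0$ by reflection, and the twisted correction term vanishes by admissibility. Properties (R3) and (R4) come from the variation formula for $\eta$-invariants \cite{APS,FL,KL}: jumps occur only where the twisted cohomology changes dimension, and on a closed $3$-manifold the continuous variation is zero. Property (R5) is the signature theorem of \cite{APS}. It extends to topological $W$ because connected sums with the $E_8$-manifold and copies of $S^2\times S^2$ make $W$ smoothable \cite[Section 8.6]{FQ} and do not change the right-hand side.

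Let $W$ be the exterior of a locally flat slice disk. Let $\epsilon\colon\pi_1W\to\Z$ be the abelianization and $t$ a meridian. For $W$ and its subspaces, a tilde denotes the infinite cyclic cover and a subscript $q$ the $q$-fold cyclic cover. Put $a=\epsilon/q\in H^1(W_q;\Z)$. The next lemma is the standard argument of Casson and Gordon.

\begin{lemma}\label{lem:acyclic}
Let $\Pi$ be a finite $p$-group, and let $\pi_1W\to\Pi\rtimes\langle t\rangle$ be a homomorphism lifting $\epsilon$. Let $r$ be a positive multiple of $q$ such that $t^r$ acts trivially on $\Pi$. If $V$ is a unitary representation of the finite group $\Gamma=\Pi\rtimes(\langle t^q\rangle/\langle t^r\rangle)$ and $u\in S^1$ is transcendental, then
\[
\rho(\partial W_q,V\otimes u^a)=\dim V\cdot\sign W_q .
\]
\end{lemma}

\begin{proof}
Let $\widehat W$ be the possibly disconnected cover of $W$ with group $\Pi\rtimes\langle t\rangle$. Since $W$ is a homology circle, $H_*(\widetilde W;\F_p)$ is finite dimensional \cite{Milnor}. The module $\F_p[\Pi]$ has a filtration with trivial quotients, so $H_*(\widehat W;\F_p)$ is finite dimensional too. Up to homotopy, $C_*(\widehat W)$ is a finite free complex over $\Z[t^{\pm r}]$. It is therefore acyclic over $\F_p(t^r)$, and hence over $\Q(t^r)$. Substituting $u^{r/q}$ for $t^r$ gives $H_*(W_q;\C[\Gamma]\otimes u^a)=0$. Every irreducible representation of $\Gamma$ is a summand of $\C[\Gamma]$, so $H_*(W_q;V\otimes u^a)=0$. Now apply (R5).
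\end{proof}

\section{Satellites of Miyazaki knots have infinite order}\label{sec:main}

We first state the proposition that will be proved in Section \ref{sec:average}.

\begin{definition}\label{def:marked}
A \emph{marked manifold} is a framed manifold $X$ with classes $a\in H^1(X;\Z)$ and $b\in H^1(X;\Q)$ such that, on each boundary torus,
\[
a(\mu)\neq0,\qquad a(\lambda)=0,\qquad b(\lambda)\ne0 .
\]
For small $\theta>0$ its \emph{averaged $\rho$-invariant} is
\[
F_X(\theta)=\int_0^1\rho\big(X,e^{2\pi i(\varphi a+\theta b)}\big)\,d\varphi .
\]
\end{definition}

The integral exists by (R3). Call a real analytic function on an interval $(0,\varepsilon)$ \emph{tame} if its derivative is algebraic over the field $\C(e^{2\pi i\theta})$. Germs of tame functions form a real vector space containing $1$ and $\theta$. It does not contain $\theta^2$. Indeed, a polynomial relation $\sum_k p_k(e^{2\pi i\theta})\theta^k=0$ would hold on all of $\C$, and translating $\theta$ by integers shows that every $p_k$ is zero.

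\begin{proposition}\label{prop:quadratic}
For every marked manifold $X$ there is a tame function $g$ such that
\[
F_X(\theta)=\pm\,2\theta^2\sum b(\mu)b(\lambda)+g(\theta)
\]
for all sufficiently small rational $\theta>0$. The sum is over the boundary tori of $X$.
\end{proposition}

Let $K,\delta,P,J$ be as in Theorem \ref{main2}, and suppose that $nP(K)\#J$ bounds a locally flat disk with exterior $W$. Passing to the reverse or the concordance inverse, we may assume that $w>0$ and $n>0$. Put $R=nP(U)\#J$. Then
\[
M=\partial W=N\cup E_1\cup\dots\cup E_n .
\]
Here each $E_i$ is a copy of the exterior of $K$, and $N$ is the $0$-surgery on $R$ with neighborhoods of the $n$ copies of $\eta$ removed. The meridian $\mu_i$ of $E_i$ is the $0$-framed longitude of the $i$th copy of $\eta$. The longitude $\lambda_i$ of $E_i$ is the meridian of that curve, up to a sign independent of $i$. We take the base point, the meridian $t$ and all basing paths in $N$.

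Put $\Lambda=\Q[t^{\pm1}]$, $\zeta=e^{2\pi i/q}$ and $\Phi=t^{q/2}+1$, the minimal polynomial of $\zeta$. Using primary decomposition, define
\begin{align*}
B&=\text{the largest summand of $H_1(\widetilde W;\Q)$ on which $\delta(t^w)$ is nilpotent},\\
Z&=\text{the largest summand of $\textstyle\bigwedge^2_\Q B$ on which $\Phi$ is nilpotent},
\end{align*}
where $t$ acts diagonally on $\bigwedge^2B$. We do not assume that $t$ acts semisimply. Let $[x,y]\in Z$ be the projection of $x\wedge y$. Let $H$ be the group $B\times Z$ with multiplication
\[
(x,z)(x',z')=\big(x+x',\,z+z'+\tfrac12[x,x']\big).
\]
The commutator of these two elements is $(0,[x,x'])$, and $t$ acts on $H$ by an automorphism.

\begin{lemma}\label{lem:lift}
The natural map $\pi_1W\to B\rtimes\langle t\rangle$ lifts to a homomorphism $f\colon\pi_1W\to H\rtimes\langle t\rangle$ with $f(t)=t$.
\end{lemma}

\begin{proof}
The obstruction to lifting lies in $H^2(\pi_1W;Z)$, which injects into $H^2(W;Z)$. The module $Z$ is an iterated extension of copies of $\Lambda/\Phi=\Q(\zeta)$. The chain complex of $W$ relative to a meridian, with coefficients in $\Z[\zeta]$, becomes acyclic over $\Z[\zeta]/(1-\zeta)=\F_2$. It is therefore acyclic over $\Q(\zeta)$, as is the chain complex of the meridian. Hence $H^2(W;Z)=0$ and a lift exists. Since $t-1$ is invertible on $Z$, conjugation by an element of $Z$ arranges that $f(t)=t$.
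\end{proof}

Write $A_K$ for the rational Alexander module of $K$, on which the meridian $\mu$ acts. A Seifert surface expresses the longitude as $\lambda=\prod_k[g_k,g_k']$, with $g_k,g_k'$ in the commutator subgroup of the knot group. Put
\[
\omega=\sum_k g_k\wedge g_k'\in\textstyle\bigwedge^2A_K .
\]
As a form on $A_K^*$, this is the cup product on the infinite cyclic cover of the $0$-surgery, evaluated on the capped Seifert surface. By Milnor duality it is non-degenerate and $\mu$-invariant \cite{Milnor}. The roots $\alpha$ of $\delta$ are simple eigenvalues of $\mu$ and differ from $\pm1$. If $v_\alpha\in A_K\otimes\C$ are eigenvectors, the component of $\omega$ in the $\delta$-primary part is therefore
\begin{equation}\label{eq:omega}
\sum_{\{\alpha,\alpha^{-1}\}}k_\alpha\,v_\alpha\wedge v_{\alpha^{-1}},\qquad\text{with all }k_\alpha\ne0 .
\end{equation}
Each inclusion $E_i\subset W$ induces a map $A_K\to B$ that turns $\mu$ into $t^w$. It kills all primary parts other than that of $\delta$.

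\begin{lemma}\label{lem:longitude}
The element $c_i=f(\lambda_i)$ is a non-zero element of $Z$ for each $i$.
\end{lemma}

\begin{proof}
By the commutator formula in $H$, the element $c_i$ is the image of $\omega$ under $\bigwedge^2A_K\to\bigwedge^2B\to Z$.

The Alexander module of $P(K)$ is the sum of that of $P(U)$ and the induced module $\Lambda\otimes_{\Q[t^{\pm w}]}A_K$, which is carried by the companion \cite{LM}. So the $i$th copy of $P(K)$ contributes a summand $\Lambda/\delta(t^w)$ to $H_1(\widetilde M;\Q)$, on which the Blanchfield form is non-singular. Over $\C$ this summand has one eigenline for each root $\beta$ of $\delta(t^w)$. Let $\Omega$ be the set of roots whose eigenlines survive in $B\otimes\C$. This set is Galois invariant. The kernel of $H_1(\widetilde M;\Q)\to H_1(\widetilde W;\Q)$ is isotropic for the Blanchfield form (see \cite[Theorem 4.4]{COT}), so $\Omega$ contains at least one member of each pair $\{\beta,\beta^{-1}\}$.

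We claim that there is $\beta\in\Omega$ with $\zeta\beta^{-1}\in\Omega$. Suppose not. For every $\beta\in\Omega$, the root $\zeta\beta^{-1}$ is then outside $\Omega$, so its inverse $\zeta^{-1}\beta$ lies in $\Omega$. Thus $\zeta\Omega=\Omega$. Together with $\zeta\beta^{-1}\notin\Omega$, this gives $\beta^{-1}\notin\Omega$. Hence $\Omega$ consists of exactly half of the roots. The Galois group is transitive on the roots of $\delta$, so each set $\{\beta\in\Omega\mid\beta^w=\alpha\}$ has $w/2$ elements. But such a set is a union of free $\langle\zeta\rangle$-orbits, and $q$ does not divide $w/2$. This proves the claim.

The vector $1\otimes v_\alpha$ generates $\C[t^{\pm1}]/(t^w-\alpha)$. Its image in $B\otimes\C$ is therefore $\sum y_\beta$, summed over $\beta\in\Omega$ with $\beta^w=\alpha$, where $y_\beta$ is a non-zero $\beta$-eigenvector. Substitute this in \eqref{eq:omega}. The resulting terms $y_\beta\wedge y_{\beta'}$ are linearly independent, and projection to $Z$ retains those with $\Phi(\beta\beta')=0$. By the claim there is at least one such term.
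\end{proof}

Let $Z_0\subset Z$ be the $\Lambda$-submodule generated by $c_1,\dots,c_n$. The coprimality hypothesis makes the image of the pattern group virtually abelian.

\begin{lemma}\label{lem:pattern}
We have $\Phi Z_0=0$ and $f(\pi_1N)\subset Z_0\rtimes\langle t\rangle$. In particular, $f$ maps $\pi_1N_q$ into the abelian group $Z_0\times\langle t^q\rangle$.
\end{lemma}

\begin{proof}
Since $\lambda_i$ commutes with $\mu_i$, the submodule of $H_1(\widetilde N;\Q)$ generated by the $\lambda_i$ is annihilated by $t^w-1$. The quotient by this submodule is the Alexander module $A_R$. Both $t^w-1$ and $\Delta_R$ are coprime to $\delta(t^w)$, so $H_1(\widetilde N;\Q)\to B$ is zero. Thus $f$ induces a $\Lambda$-linear map $H_1(\widetilde N;\Q)\to Z$. It follows that $Z_0$ is annihilated by $t^w-1$ and by a power of $\Phi$, and hence by $\Phi$. Finally, $\Phi(1)=2$ shows that $\Phi$ does not divide $\Delta_R$. So the induced map $A_R\to Z/Z_0$ is zero.
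\end{proof}

Next we use the symmetry of $K$. Let $E$ be one of the $E_i$, based by any path in $N$. Since $K$ is $-$amphicheiral, there is an orientation reversing diffeomorphism $h$ of $E$ that restricts on $\partial E$ to the reflection $(\mu,\lambda)\mapsto(\mu,\lambda^{-1})$. We base $E$ at a fixed point of this reflection. For $g$ in the commutator subgroup $(\pi_1E)'$, write $f(g)=(x(g),z(g))\in H$.

\begin{lemma}\label{lem:symmetry}
There is a rational Laurent polynomial $s$ such that, for all $g\in(\pi_1E)'$,
\[
x(h_*g)=s(t^w)\,x(g),\qquad x(g)=-s(t^{-w})\,x(h_*g),\qquad z(h_*g)=-z(g).
\]
\end{lemma}

\begin{proof}
The map $h_*$ commutes with $\mu$, so it acts on the $\delta$-primary part $\Q[\mu^{\pm1}]/\delta$ of $A_K$ as multiplication by some $s(\mu)$. It reverses the class of a Seifert surface, so $h_*\omega=-\omega$. By \eqref{eq:omega}, $s(\alpha)s(\alpha^{-1})=-1$ for each root $\alpha$ of $\delta$. This gives the first two formulas.

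Let $B_E$ be the image of $A_K$ in $B$. Since $t^w$ is unipotent on $Z$, the images of $v_\alpha$ and $v_{\alpha'}$ have bracket zero unless $\alpha\alpha'=1$. Hence $\sigma(x,z)=(s(t^w)x,-z)$ is an automorphism of the subgroup $B_E\times Z\subset H$, and it commutes with $t^w$. By Lemma \ref{lem:pattern}, conjugation by $f(\mu)$ acts on $H$ as $t^w$. So $f\circ h_*$ and $\sigma\circ f$ are $\mu$-equivariant homomorphisms $(\pi_1E)'\to H$ that agree modulo the central subgroup $Z$. They differ by an equivariant linear map $A_K\to Z$. This map is zero, because $\mu-1$ is invertible on $A_K$ and $t^w-1$ is nilpotent on $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}, assuming Proposition \ref{prop:quadratic}]
Since $q$ divides $w$, the cover $M_q$ is the union of $N_q$ and $nq$ copies $E_{ij}$ of the exterior of $K$, where $j\in\Z/q$. Frame the tori by the lifts $(\mu_{ij},\lambda_{ij})$, reversing all the $\lambda_{ij}$ where the boundary orientation requires it.

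\smallskip\noindent\emph{Step 1: a marking of $N_q$.}
Let $\chi\colon Z_0\to\Q$ be linear. Extend it to $Z_0\times\langle t^q\rangle$ by $\chi(t^q)=0$, and put $b=\chi\circ f\in H^1(N_q;\Q)$. As before, $a=\epsilon/q$. Then $a(\mu_{ij})=w/q$, $a(\lambda_{ij})=0$ and $b(\lambda_{ij})=\pm\chi(t^jc_i)$.

Put $L_j=\lk(\eta_0^+,\eta_j)$ in $\Sigma_q(P(U))$, where $\eta_0^+$ is the lift of the $0$-framed push-off next to $\eta_0$. Then $L_j=L_{-j}$. Lifting a disk bounded by $\eta$ shows that $\sum_jL_j=0$. Consequently $\sum_jL_j\zeta^j=-\kappa(P)$.

Since $b$ vanishes on the lifted meridian $t^q$, it defines a class on the complement in $\Sigma_q(R)$ of the lifts of the copies of $\eta$. Such a class is determined, through linking numbers, by its values on the meridians of these curves. Curves in different connected summands do not link, so $b(\mu_{ij})=\pm\sum_kL_{k-j}\,\chi(t^kc_i)$. All the signs are independent of $i$ and $j$. Therefore
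\[
\sum_{i,j}b(\mu_{ij})b(\lambda_{ij})=\pm Q(\chi),\qquad
Q(\chi)=\sum_{i,j,k}L_{k-j}\,\chi(t^jc_i)\,\chi(t^kc_i).
\]

By Lemmas \ref{lem:longitude} and \ref{lem:pattern}, $Z_0$ is a non-zero vector space over $\Q(\zeta)$. Choose a $\Q$-linear map $\xi\colon Z_0\to\C$ with $\xi(tz)=\zeta\xi(z)$ and $\operatorname{Re}\xi\ne0$. Extending $Q$ to real functionals, we get
\[
Q(\operatorname{Re}\xi)=-\kappa(P)\sum_{i,j}\big(\operatorname{Re}\xi(t^jc_i)\big)^2\neq0 .
\]
So $Q$ is a non-zero quadratic form. Each $t^jc_i$ is non-zero, and hence we can fix a rational $\chi$ with $Q(\chi)\ne0$ and $\chi(t^jc_i)\ne0$ for all $i,j$. Rescale $\chi$ so that $b$ is integral. Now $(N_q,a,b)$ is a marked manifold.

\smallskip\noindent\emph{Step 2: unitary representations.}
Choose bases of $B$ and $Z$, the latter extending a basis of $Z_0$. Consider the matrices of $t^{\pm1}$, of the bracket and of $\chi$, the coefficients of $s$, and the coordinates of the images under $f$ of finitely many generators of $\pi_1W$. Let $p$ be any odd prime that divides none of their denominators. Reduction modulo $p$ gives a finite $p$-group $\Pi$ in place of $H$, a subgroup $\Pi_0\subset\Pi$ in place of $Z_0$, and a homomorphism $\pi_1W\to\Pi\rtimes\langle t\rangle$.

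Choose a positive multiple $r$ of $pw$ such that $t^r$ acts trivially on $\Pi$, and let $\Gamma$ be as in Lemma \ref{lem:acyclic}. The subgroup $\Pi_0$ is central in $\Gamma$. For $\theta\in\frac1p\Z$, let $V$ be the representation of $\Gamma$ induced from the character $e^{2\pi i\theta\chi}$ of $\Pi_0$, with $\chi$ reduced modulo $p$. Then $\Pi_0$ acts on $V$ by this character, and elements outside $\Pi_0$ have trace zero. We take $0<\theta<1/\max|b(\lambda_{ij})|$. Each $\lambda_{ij}$ then acts as a non-trivial scalar, so all bundles below are admissible.

On $N_q$, Lemma \ref{lem:pattern} shows that $V$ is a sum of characters $e^{2\pi i(\varphi_k a+\theta b)}$, where the $e^{2\pi i\varphi_k}$ are the eigenvalues of $t^q$. Hence
\begin{equation}\label{eq:N}
\int_0^1\rho\big(N_q,V\otimes e^{2\pi i\varphi a}\big)\,d\varphi=\dim V\cdot F_{N_q}(\theta).
\end{equation}

On $E=E_{ij}$ we claim that $h^*V\cong\overline V$. We compare traces at $g\mu^k$, where $g\in(\pi_1E)'$. If $r$ does not divide $kw$, then $g\mu^k$ and $h_*(g)\mu^k$ both have trace zero. If $r$ divides $kw$, then $p$ divides $k$. Since $f(\mu)\in Z_0\times\langle t^w\rangle$, the element $\mu^k$ is then trivial in $\Gamma$. By Lemma \ref{lem:symmetry}, $g$ maps into $\Pi_0$ exactly when $h_*g$ does, and in that case their images are mutually inverse. So the two traces are always complex conjugate, which proves the claim. Since $h^*a=a$ and $h$ reverses orientation, (R1) gives
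\begin{equation}\label{eq:E}
\rho(E,V\otimes u^a)=-\rho(E,\overline V\otimes u^a)=-\rho(E,V\otimes\bar u^{a}).
\end{equation}

\smallskip\noindent\emph{Step 3: the contradiction.}
Let $u\in S^1$ be transcendental. Apply Lemma \ref{lem:acyclic} and (R2) to $u$ and to $\bar u$, and add the results. The terms from the $E_{ij}$ cancel by \eqref{eq:E}, leaving
\[
\rho(N_q,V\otimes u^a)+\rho(N_q,V\otimes\bar u^a)=2c\dim V,
\]
where $c$ does not depend on $p$, $\theta$ or $u$. Almost every $u$ is transcendental. Integrating and using \eqref{eq:N}, we find that $F_{N_q}(\theta)=c$.

As $p$ varies, the values of $\theta$ that we have used are dense in an interval $(0,\varepsilon)$. By Proposition \ref{prop:quadratic} and continuity, $\pm2Q(\chi)\theta^2+g(\theta)=c$ for all small $\theta>0$, with $g$ tame. Since $Q(\chi)\ne0$, this makes $\theta^2$ tame, which is false.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
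Here $q=2$ and $\kappa(P)=2\lk(\eta_0,\eta_1)$. By \cite[Section 3.1]{JKM}, for any pattern of even winding number $w$ there is an integer $m$ such that, in $\Sigma_2(P(U))$,
\[
\lk(\eta_0,\eta_1)=\frac w2+\frac{2m}{|H_1(\Sigma_2(P(U)))|}.
\]
Both $w/2$ and $|H_1(\Sigma_2(P(U)))|$ are odd, so $\kappa(P)\ne0$. Apply Theorem \ref{main2} with $\delta=\Delta_K$ and $J=U$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rank}]
The pattern $P\#-P(U)$ sends $U$ to a ribbon knot, so it preserves rational sliceness. Each $K_i$ is rationally slice by \cite{KW}.

The polynomials $\Delta_{K_i}(t^w)$ are pairwise coprime, so only finitely many share a factor with $\Delta_{P(U)}$. Discard the corresponding knots. A non-trivial linear combination of the others has the form $nP(K_i)\#J$ with $n\ne0$, where $\Delta_J$ is a product of copies of $\Delta_{P(U)}$ and of $\Delta_{K_j}(t^w)$ with $j\ne i$. By Theorem \ref{main2} it is not topologically slice.
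\end{proof}

\begin{remark}\label{rem:odd}
If $\delta(t^w)$ has the form $p(t)p(t^{-1})$ up to a unit, then by Galois symmetry exactly $w/2$ roots of $p$ lie over each root of $\delta$. This is impossible for odd $w$. Combining this with Theorem \ref{main1}, we see that an unknotted pattern can make a Miyazaki knot topologically slice only if its winding number is divisible by $4$.
\end{remark}

\section{Examples of patterns}\label{sec:examples}

When $4$ divides $w$, the condition $\kappa(P)\ne0$ has to be checked. It clearly holds if the numbers $\lk(\eta_0,\eta_j)$, $j\ne0$, are all non-negative and not all zero. For unknotted patterns it can be read from a diagram.

\begin{example}\label{ex:braids}
Suppose that $P(U)=U$, and draw $\eta$ as an annular diagram around the axis $P(U)$. A crossing $c$ has a sign $e_c$, and it divides $\eta$ into two loops of winding numbers $k_c$ and $w-k_c$. In $\Sigma_q(U)=S^3$ it lifts to one crossing between $\eta_j$ and $\eta_{j+k_c}$ for each $j$. Hence
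\[
\kappa(P)=\sum_ce_c\Big(1-\cos\frac{2\pi k_c}{q}\Big).
\]
For instance, the closure of $\sigma_1^{e_1}\cdots\sigma_{w-1}^{e_{w-1}}$, with $e_k=\pm1$, is an unknot $\eta$, and its axis is a pattern with $\kappa=\sum_ke_k(1-\cos(2\pi k/q))$. Taking all $e_k=1$ gives the $(w,1)$-cable, with $\kappa=w$. The braid $\sigma_1\sigma_2^{-1}\sigma_3$ gives $\kappa=0$.
\end{example}

The condition persists under further satellite operations.

\begin{proposition}
Let $P_1$ and $P_2$ have non-zero winding numbers, the second one even, and let $P(K)=P_1(P_2(K))$. Then $\kappa(P)\ne0$ if and only if $\kappa(P_2)\ne0$.
\end{proposition}

\begin{proof}
Let $q_i$ be the largest power of $2$ dividing the winding number of $P_i$, so that $q=q_1q_2$. The exterior of $P_2(U)\cup\eta$ lies in the exterior of $P(U)\cup\eta$. Its preimage in $\Sigma_q(P(U))$ consists of $q_1$ copies of its $q_2$-fold cover. On one copy, consider the cohomology class
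\[
\gamma\longmapsto\sum_je^{2\pi ij/q_2}\lk(\gamma,\eta_j),
\]
computed in $\Sigma_{q_2}(P_2(U))$. It vanishes on the torus around the branch set, so it extends by zero over the complement of the lifts of $\eta$ in $\Sigma_q(P(U))$. Its values on their meridians form an eigenvector of the matrix $(L_{k-j})$ of $P$, with eigenvalue $-\kappa(P_2)$. The deck transformation of order two negates this vector. On the space of such vectors, the eigenvalues of $(L_{k-j})$ are the Galois conjugates of $-\kappa(P)$.
\end{proof}

\section{Averaged $\rho$-invariants detect framings}\label{sec:average}

In this section we prove Proposition \ref{prop:quadratic}. Write $F\equiv F'$ if $F-F'$ agrees with a tame function at all sufficiently small rational $\theta>0$. The \emph{type} of a boundary torus of a marked manifold is the triple
\[
(m,l,d)=(a(\mu),b(\mu),b(\lambda)).
\]
We frame $-X$ by replacing each $\lambda$ with $-\lambda$, which changes the type to $(m,l,-d)$. The following facts come from (R1) and a change of variable in the integral.

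\begin{itemize}
\item[(F1)] $F_{-X}=-F_X$, and $F$ is additive under disjoint unions.
\item[(F2)] $F_X$ is unchanged if $b$ is replaced by $-b$, or by $b+ra$ with $r\in\Q$.
\end{itemize}

\begin{lemma}\label{lem:closed}
If the boundary tori of $X$ can be grouped in pairs of types $(m,l,d)$ and $(m,l,-d)$, then $F_X\equiv0$.
\end{lemma}

\begin{proof}
Glue each pair by the reflection $(\mu,\lambda)\mapsto(\mu,-\lambda)$. The classes $a$ and $b$ extend over the result, and by (R2) the function $F_X$ changes by a constant. So we may assume that $X$ is closed.

Choose $k>0$ such that $kb$ is integral, and consider the characters $u^av^{kb}$ for $(u,v)\in S^1\times S^1$. There is a non-zero square-free polynomial $D(u,v)$ off whose zero set the twisted cohomology has constant dimension. By (R4), $\rho$ is locally constant there.

Put $v=e^{2\pi i\theta/k}$. For small $\theta>0$, the non-zero roots $u_j(\theta)$ of $D(\,\cdot\,,v)$ are distinct and are given by convergent Puiseux series in $\theta$. The function $|u_j|^2-1$ is also such a series. So each root lies on the unit circle either for all small $\theta>0$ or for none. Write those on the circle as $e^{2\pi i\varphi_j(\theta)}$. Their graphs cut $S^1\times(0,\varepsilon)$ into connected regions, on each of which $\rho$ is constant. Thus $F_X$ is a constant plus a linear combination of the $\varphi_j$.

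Each $u_j$ is algebraic over $\C(e^{2\pi i\theta})$, and this field is closed under differentiation. Hence $\varphi_j'=u_j'/(2\pi iu_j)$ is algebraic over it too, and $F_X$ is tame.
\end{proof}

The quadratic term comes from a single Dehn twist. Let $Y_0=T^2\times[0,1]$, framed by $(\mu,-\lambda)$ at one end and by $(\mu+\lambda,\lambda)$ at the other. Let $\alpha_{x,y}$ be the character with $\mu\mapsto e^{2\pi ix}$ and $\lambda\mapsto e^{2\pi iy}$.

\begin{lemma}\label{lem:twist}
There are a sign $\varepsilon_0$ and a constant $c$ such that, for all rational $y\in(0,1)$,
\[
\int_0^1\rho(Y_0,\alpha_{x,y})\,dx=2\varepsilon_0(y^2-y)+c .
\]
\end{lemma}

\begin{proof}
Let $C_r$ be the circle bundle over the torus with Euler number $r\ge2$, and let $y=k/r$ with $0<k<r$. The disk bundle of Euler number $r$ has an $r$-fold cyclic cover branched over the zero section, namely the disk bundle of Euler number $1$. The deck group acts trivially on its homology. The $G$-signature formula \cite[Section 2]{CG78} therefore gives
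\begin{equation}\label{eq:circle}
\rho(C_r,\alpha)=\pm\Big(1-\frac{2k(r-k)}{r}\Big)=\pm\big(1+2r(y^2-y)\big),
\end{equation}
where $\alpha$ is the character of the deck group taking the value $e^{2\pi iy}$ on the fiber. The sign depends only on orientation conventions. All characters with this value on the fiber are acyclic, and they form a connected set. By (R4), formula \eqref{eq:circle} holds for all of them.

Gluing $r$ copies of $Y_0$ in a cycle gives $\pm C_r$ with fiber $\lambda$, and the sign does not depend on $r$. The characters $\alpha_{x+jy,y}$, $j=0,\dots,r-1$, on the successive copies fit together because $ry\in\Z$. By (R2),
\[
\sum_{j=0}^{r-1}\rho(Y_0,\alpha_{x+jy,y})=2\varepsilon_0r(y^2-y)+c_r ,
\]
where $c_r$ depends only on $r$. Integrating over $x$ gives the asserted formula for $y\in\frac1r\Z$, with constant $c_r/r$. Comparing $r$ and $r'$ with $rr'$ shows that this constant is independent of $r$.
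\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:quadratic}]
Fix a non-zero integer $m$ and a non-zero rational number $d$. For $l,l'\in\Q$ there is a marked manifold $Y(l,l')$ with two boundary tori, of types $(m,l,d)$ and $(m,l',-d)$. Indeed, after clearing the denominators of $b$, the two types define maps $T^2\to T^2$ of opposite degrees, and the degree classifies $\Omega_2(T^2)$.

Let $G(l,l')$ be the class of $F_{Y(l,l')}$ modulo $\equiv$. It is an element of a real vector space. By Lemma \ref{lem:closed} and (F1), it does not depend on the choice of $Y(l,l')$. Applying the same lemma to $Y(l,l')\sqcup Y(l',l'')\sqcup-Y(l,l'')$ gives
\[
G(l,l')+G(l',l'')=G(l,l'').
\]
Since $m\ne0$, (F2) gives $G(l+r,l'+r)=G(l,l')$ for every $r\in\Q$. It follows that $l\mapsto G(l,0)$ is additive, and hence $\Q$-linear.

For $Y(d,0)$ we can take $Y_0$, with $a(\mu)=m$, $a(\lambda)=b(\mu)=0$ and $b(\lambda)=d$. By Lemma \ref{lem:twist} and (F2), its averaged $\rho$-invariant is $2\varepsilon_0(d^2\theta^2-|d|\theta)+c$ for small rational $\theta>0$. Thus $G(d,0)\equiv2\varepsilon_0d^2\theta^2$, and by linearity
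\begin{equation}\label{eq:G}
G(l,0)\equiv2\varepsilon_0\,ld\,\theta^2\qquad\text{for all }l\in\Q.
\end{equation}

Now let $X$ have boundary types $(m_j,l_j,d_j)$. For each $j$, form $Y_j=Y(l_j,0)$ using $m_j$ and $d_j$, and put
\[
X'=X\sqcup\bigsqcup_j-Y_j .
\]
Each torus of $X$ is paired with a torus of some $-Y_j$, and the remaining tori have types $(m_j,0,d_j)$. Let $X''$ be a second copy of $X'$, with the same orientation but with $b$ replaced by $-b$. Its remaining tori have types $(m_j,0,-d_j)$. So Lemma \ref{lem:closed} applies to $X'\sqcup X''$, and (F2) gives $2F_{X'}\equiv0$. By (F1) and \eqref{eq:G},
\[
F_X\equiv\sum_jF_{Y_j}\equiv2\varepsilon_0\theta^2\sum_jl_jd_j .\qedhere
\]
\end{proof}

Our argument gives no conclusion when $\kappa(P)=0$, and Example \ref{ex:braids} shows that this happens for $w=4$. We therefore leave the following part of the opening question unanswered.

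\begin{question}
Let $P$ be an unknotted pattern whose winding number is a non-zero multiple of $4$, and suppose that $\kappa(P)=0$. Can $P(K)$ be topologically slice for a Miyazaki knot $K$?
\end{question}

\begin{thebibliography}{DKMPS}

\bibitem[APS]{APS} M. F. Atiyah, V. K. Patodi and I. M. Singer, \emph{Spectral asymmetry and Riemannian geometry II, III}, Math. Proc. Cambridge Philos. Soc. \textbf{78} (1975) and \textbf{79} (1976).

\bibitem[CG78]{CG78} A. J. Casson and C. McA. Gordon, \emph{On slice knots in dimension three}, Proc. Sympos. Pure Math. \textbf{32}, Part 2, 1978.

\bibitem[CG83]{CG83} A. J. Casson and C. McA. Gordon, \emph{A loop theorem for duality spaces and fibred ribbon knots}, Invent. Math. \textbf{74} (1983).

\bibitem[CG86]{CG86} A. J. Casson and C. McA. Gordon, \emph{Cobordism of classical knots}, Progr. Math. \textbf{62}, Birkh\"auser, 1986.

\bibitem[CHH]{CHH} T. D. Cochran, S. Harvey and P. D. Horn, \emph{Higher-order signature cocycles for subgroups of mapping class groups and homology cylinders}, Int. Math. Res. Not. (2012).

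\bibitem[COT]{COT} T. D. Cochran, K. E. Orr and P. Teichner, \emph{Knot concordance, Whitney towers and $L^2$-signatures}, Ann. of Math. \textbf{157} (2003).

\bibitem[DKMPS]{DKMPS} I. Dai, S. Kang, A. Mallick, J. Park and M. Stoffregen, \emph{The $(2,1)$-cable of the figure-eight knot is not smoothly slice}, Invent. Math. \textbf{238} (2024).

\bibitem[FL]{FL} M. Farber and J. Levine, \emph{Jumps of the eta-invariant}, Math. Z. \textbf{223} (1996).

\bibitem[FQ]{FQ} M. H. Freedman and F. Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem[Fri]{Fri} S. Friedl, \emph{Eta invariants as sliceness obstructions and their relation to Casson--Gordon invariants}, Algebr. Geom. Topol. \textbf{4} (2004).

\bibitem[HKPS]{HKPS} J. Hom, S. Kang, J. Park and M. Stoffregen, \emph{Linear independence of rationally slice knots}, Geom. Topol. \textbf{26} (2022).

\bibitem[JKM]{JKM} R. Johanningsmeier, H. Kim and A. N. Miller, \emph{A partial resolution of Hedden's conjecture on satellite homomorphisms}, arXiv:2308.06890.

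\bibitem[KPT1]{KPT1} S. Kang, J. Park and M. Taniguchi, \emph{Cables of the figure-eight knot via real Fr{\o}yshov invariants}, arXiv:2405.09295.

\bibitem[KPT2]{KPT2} S. Kang, J. Park and M. Taniguchi, \emph{Smooth concordance of cables of the figure-eight knot}, arXiv:2505.03720.

\bibitem[KW]{KW} M. H. Kim and Z. Wu, \emph{On rational sliceness of Miyazaki's fibered, $-$amphicheiral knots}, arXiv:1604.04870.

\bibitem[KL]{KL} P. Kirk and M. Lesch, \emph{On the rho invariant for manifolds with boundary}, Algebr. Geom. Topol. \textbf{3} (2003).

\bibitem[Let]{Let} C. F. Letsche, \emph{An obstruction to slicing knots using the eta invariant}, Math. Proc. Cambridge Philos. Soc. \textbf{128} (2000).

\bibitem[Lev]{Lev} J. Levine, \emph{Link invariants via the eta invariant}, Comment. Math. Helv. \textbf{69} (1994).

\bibitem[LMP]{LMP} T. Lidman, A. N. Miller and J. Pinz\'on-Caicedo, \emph{Linking number obstructions to satellite homomorphisms}, arXiv:2207.14198.

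\bibitem[LM]{LM} C. Livingston and P. Melvin, \emph{Abelian invariants of satellite knots}, Lecture Notes in Math. \textbf{1167}, Springer, 1985.

\bibitem[Mill]{Miller} A. N. Miller, \emph{Homomorphism obstructions for satellite maps}, arXiv:1910.03461.

\bibitem[Miln]{Milnor} J. Milnor, \emph{Infinite cyclic coverings}, Conference on the Topology of Manifolds, Prindle, Weber \& Schmidt, 1968.

\bibitem[Miy]{Miy} K. Miyazaki, \emph{Nonsimple, ribbon fibered knots}, Trans. Amer. Math. Soc. \textbf{341} (1994).

\end{thebibliography}
\end{document}
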